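\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Sph{\mathbb{S}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\del{\partial}
\newcommand\im{\mathrm{im}}
\newcommand\coker{\mathrm{coker}}
\newcommand\wt[1]{\widetilde{#1}}
\newcommand\hB{\widehat B}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{The Gromoll filtration and the derivative map:\\ Almost all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $i\geq 1$. We prove that for all $n$ outside a set of density zero, the Gromoll map
$$\pi_i\Diff_\del(D^{n-i-1})\to\Theta_n/bP_{n+1}$$
is onto and the derivative map vanishes on its source. So, modulo boundaries of parallelisable manifolds, Cerf's theorem $\Gamma^n_2=\Theta_n$ extends to every stage of the Gromoll filtration in almost all dimensions. We deduce this from a theorem without exceptional large dimensions: a homotopy sphere of high Adams filtration lies deep in the Gromoll filtration, modulo $bP_{n+1}$.

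The proof uses a bordism theory of piecewise linear manifolds with no homology near the middle dimension, Morlet's disjunction lemma, and the periodicity theorem of Hopkins and Smith.
\end{abstract}

\section{Introduction}
For $n=k+i+1$, the group $\pi_i\Diff_\del(D^k)$ has two classical invariants,
\[ A\colon \pi_i\Diff_\del(D^k)\to\Theta_n \qquad\text{and}\qquad d_*\colon\pi_i\Diff_\del(D^k)\to\pi_{n-1}SO_k.\]
The first regards a family of diffeomorphisms as one diffeomorphism of $D^{n-1}$ and forms the associated twisted sphere. The second is induced by differentiation. The images $\Gamma^n_{i+1}:=\im(A)$ form the Gromoll filtration
$\Theta_n=\Gamma^n_1\supset\Gamma^n_2\supset\cdots$
of the group of homotopy spheres \cite{G}. Cerf \cite{Ce} proved that $\Gamma^n_2=\Theta_n$ for $n\geq7$. The next step fails: by work of Weiss, the generator of $bP_{4m}$ is not in $\Gamma_3^{4m-1}$ (see \cite[\S6.6]{W-W2}).

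Little is known in general about the filtration on $\Theta_n/bP_{n+1}\subset\coker(J_n)$. Odd torsion lifts through $A$ in the concordance stable range (compare \cite{B-L2}). At the prime $2$, lifts have been constructed for particular spheres, by plumbing \cite{A-B-K,C-S-S2} and by compositions and Toda brackets \cite{B-L,C-S,C-S-S1}. Wang \cite{Wg2} determined several groups with $n\leq18$ and showed that $\Gamma_4^{4m-1}$ has index two for $m\geq4$. As far as we know, there is no $i\geq4$ for which $A$ was known to map onto $\Theta_n/bP_{n+1}$ for infinitely many $n$. As for $d_*$, Burghelea and Lashof \cite{B-L} conjectured that it vanishes for $i<k-3$, and Crowley, Schick and Steimle \cite{C-S-S2} disproved this with an example in $\pi_5\Diff_\del(D^{11})$.

We answer both questions, for each $i$, in almost all dimensions. Let $\beta(n)$ be the number of maximal strings of ones in the binary expansion of $n$.

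\begin{theorem}\label{thm:main}
For every $i\geq1$ there is a number $c_i$ such that, if $\beta(n)>c_i$ and $k=n-i-1$, then:
\begin{enumerate}
\item[(a)] $\Theta_n=\Gamma^n_{i+1}+bP_{n+1}$. In particular $\Gamma^n_{i+1}=\Theta_n$ if $n$ is even.
\item[(b)] The map $d_*\colon\pi_i\Diff_\del(D^k)\to\pi_{n-1}SO_k$ is zero.
\end{enumerate}
\end{theorem}

Only $O((\log X)^{2c_i})$ of the integers $n\leq X$ are excluded. Infinitely many exceptions are necessary: for $i\geq2$ and $n$ a large power of $2$, (a) and (b) cannot both hold (see Section \ref{s:cr}). Part (b) says that the conjecture of Burghelea and Lashof is true in each fixed degree for almost all $k$.

No description of $\Theta_n$ is available in the dimensions concerned, so the spheres cannot be treated one at a time. Instead we compare the Gromoll filtration with the mod $2$ Adams filtration of $\pi_n^s$. By convention, elements of odd order have infinite Adams filtration.

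\begin{theorem}\label{thm:adams}
For every $i\geq1$ there is a number $s_i$ such that the following holds for all large $n$. If the normal invariant of $\Sigma\in\Theta_n$ in $\coker(J_n)$ has a representative of Adams filtration at least $s_i$, then there is an $f\in\pi_i\Diff_\del(D^{n-i-1})$ with
\[A(f)-\Sigma\in bP_{n+1}\qquad\text{and}\qquad d_*(f)=0.\]
\end{theorem}

For $k$ large compared with $i$, Weiss and Williams \cite{W-W1} describe the homotopy groups of the quotient $\wt\Diff_\del(D^k)/\Diff_\del(D^k)$ of block diffeomorphisms by diffeomorphisms in terms of Waldhausen's Whitehead spectrum of a point. To pass to $\pi_i\Diff_\del(D^k)$ one needs the maps from the groups of homotopy spheres to these groups. Theorem \ref{thm:main} reduces this problem to the cyclic groups $bP_*$.

\begin{corollary}\label{cor:main}
Let $n=k+i+1$ and $\beta(n)>1+\max(c_i,c_{i+1})$. There is an exact sequence
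\[bP_{n+2}\to\pi_{i+1}\bigl(\wt\Diff_\del(D^k)/\Diff_\del(D^k)\bigr)\to\pi_i\Diff_\del(D^k)\xrightarrow{A}\Theta_n\to T\to0,\]
where $T$ is a quotient of $bP_{n+1}$ of order dividing $2^i$.
\end{corollary}

For example, $\pi_2(\wt\Diff_\del(D^k)/\Diff_\del(D^k))=\Z/2$ for large $k$ \cite{Wg1}. Hence $\pi_1\Diff_\del(D^k)$ has order $2|\Theta_{k+2}|$ for almost all odd $k$. Likewise, Wang's isomorphism $\pi_2\Diff_\del(D^{4m-1})\cong\Gamma_3^{4m+2}$ \cite{Wg2} becomes $\pi_2\Diff_\del(D^{4m-1})\cong\Theta_{4m+2}$ for almost all $m$.

\section{Proofs}\label{s:proofs}
We first derive the results of the introduction from four lemmas, and then prove the lemmas. Throughout, $i\geq1$ is fixed,
\[l:=i+1,\qquad n=k+l,\]
and $k$ is sufficiently large in terms of $l$.

Morlet's isomorphism $\pi_i\Diff_\del(D^k)\cong\pi_n(PL_k/O_k)$ identifies, up to signs, $A$ with the stabilisation to $\pi_n(PL/O)=\Theta_n$ and $d_*$ with the boundary map to $\pi_{n-1}O_k$; see \cite{B-L,C-S-S2}. So $A(\ker d_*)$ is the image of
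\[\pi_nPL_k\to\pi_nPL\to\Theta_n.\]
The second map is onto, because homotopy spheres are stably parallelisable. We write $J\colon\pi_nPL\to\pi_nG=\pi_n^s$ for the PL $J$-homomorphism. If $z\in\pi_nPL$ maps to $\Sigma$, then $J(z)$ represents the normal invariant of $\Sigma$. In particular $\ker(J)$ maps into $bP_{n+1}$.

Let $F:=PL/PL_k$, which is $(k-1)$-connected \cite{H-W}, and write $\bar z\in\pi_nF$ for the image of $z\in\pi_nPL$. This is the obstruction to lifting $z$ to $\pi_nPL_k$. The first lemma collects standard consequences of concordance theory.

\begin{lemma}\label{lem:stable}
(a) The map $d_*$ vanishes on $A^{-1}(bP_{n+1})$. Moreover $2^i\Theta_n\subset\Gamma^n_{i+1}$, and $\Theta_n/A(\ker d_*)$ is a $2$-group.

(b) Every $\bar z$ has finite order. The torsion subgroup of $\pi_nF$ is annihilated by an integer $e>0$ which depends only on $l$.
\end{lemma}

We will detect $\bar z$ in a bordism group. For a fibration $X\to BPL$, an \emph{$X$-manifold} is a PL manifold with a lift of its stable tangent bundle to $X$. By PL transversality \cite{Wil}, the bordism groups $\Omega_*(X)$ are the homotopy groups of the Thom spectrum $MX$ of the inverse of the universal bundle. Put
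\[r:=l+4,\qquad q:=\lfloor k/2\rfloor-5,\qquad t:=\lfloor n/2\rfloor+5.\]
Let $B\to BPL$ be the $r$-connected cover; note that it does not depend on $k$. Let $K$ be the $q$-skeleton of a CW model of $B$ of finite type, and let
\[K\to B'\to B\]
be the Moore--Postnikov factorisation in which $K\to B'$ is $t$-connected and the fibre $\Phi'$ of $B'\to B$ has no homotopy in degrees $\geq t$. Then $\pi_j\Phi'=0$ unless $q\leq j<t$. The space $B'$ is $r$-connected, has finite type, and has no homology in degrees strictly between $q$ and $t$. Finally, let
\[\hB:=B'\times_{BPL}BPL_k\]
be the homotopy pullback, so that $\hB\to B'$ has fibre $F$. There are homomorphisms
\[u\colon\pi_n^s\to\Omega_n(\hB)\qquad\text{and}\qquad\iota\colon\pi_nF\to\Omega_n(\hB).\]
The map $u$ is induced by the bottom cell $\Sph\to M\hB$, and regards a framed manifold as a $\hB$-manifold. The map $\iota$ sends $g\colon S^n\to F$ to the boundary of the framed disk $D^{n+1}$, with its $B'$-structure lifted to $\hB$ by means of $g$.

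\begin{lemma}\label{lem:sequence}
There is an exact sequence
\begin{equation}\label{eq:seq}
\Omega_{n+1}(\hB)\to\Omega_{n+1}(B')\xrightarrow{o}\pi_nF\xrightarrow{\iota}\Omega_n(\hB)\xrightarrow{p}\Omega_n(B'),
\end{equation}
and $\iota(\bar z)=\pm u(J(z))$ for all $z\in\pi_nPL$.
\end{lemma}

The next two lemmas are the geometric and the homotopy-theoretic halves of the argument.

\begin{lemma}\label{lem:geometry}
(a) The kernel of $\iota$ is $\{\bar z\mid J(z)=0\}$.

(b) There is a subgroup $\mathcal F\subset\Omega_n(\hB)$ on which $p$ is injective, such that $\Omega_n(B')/p(\mathcal F)$ is isomorphic to $0$, $\Z/2$ or $\Z$.
\end{lemma}

\begin{lemma}\label{lem:divisible}
For every $a\geq1$ there is a number $s$, depending only on $a$ and $l$, such that $u(x)\in2^a\Omega_n(\hB)$ for all $x\in\pi_n^s$ of Adams filtration at least $s$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:adams}]
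By Lemmas \ref{lem:geometry}(a) and \ref{lem:stable}(b), $\im(\iota)$ is the quotient of $\pi_nF$ by a torsion subgroup, so its torsion is annihilated by $e$. By \eqref{eq:seq} and Lemma \ref{lem:geometry}(b), the sequence
\[0\to\im(\iota)\to\Omega_n(\hB)/\mathcal F\to\Omega_n(B')/p(\mathcal F)\]
is exact. Hence $2e$ annihilates the torsion of $\Omega_n(\hB)/\mathcal F$. Let $2^a$ be the largest power of $2$ dividing $2e$, and let $s_i$ be the number given by Lemma \ref{lem:divisible}.

Suppose that $x\in\pi_n^s$ represents the normal invariant of $\Sigma$ and has filtration at least $s_i$. By Lemma \ref{lem:stable}(a) we may replace $\Sigma$ and $x$ by odd multiples, so we assume that the order of $x$ is a power of $2$. Lift $\Sigma$ to $z\in\pi_nPL$. After adding an element of $\pi_nO$, we have $J(z)=x$.

Now $u(x)=2^ay$ for some $y$, which has finite order. So the class of $u(x)$ in $\Omega_n(\hB)/\mathcal F$ has odd order, and is therefore zero. Since $u(x)=\pm\iota(\bar z)$ and $\im(\iota)$ injects into this quotient, $\iota(\bar z)=0$. By Lemma \ref{lem:geometry}(a) there is a $z_0\in\ker(J)$ such that $z-z_0$ lifts to $\pi_nPL_k$. Thus $\Sigma\in A(\ker d_*)+bP_{n+1}$.
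\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $\mathcal A$ be the mod $2$ Steenrod algebra. If $\pi_n^s$ has an element of Adams filtration exactly $s$, then $\mathrm{Ext}_{\mathcal A}^{s,n+s}(\mathbb F_2,\mathbb F_2)\neq0$. The $E_1$-term of the May spectral sequence is polynomial on classes of homological degree one whose internal degrees have the form $2^a-2^b$ \cite[\S3.2]{R}. So $n$ is a sum of $3s$ numbers of the form $\pm2^a$. Adding or subtracting a power of $2$ raises $\beta$ by at most one, as long as the result is non-negative. Hence $\beta(n)\leq3s$.

Choose $c_i\geq3s_i$ so large that $\beta(n)>c_i$ forces $n$ to be large. Then Theorem \ref{thm:adams} applies to every $\Sigma\in\Theta_n$, which proves (a). Given $f\in\pi_i\Diff_\del(D^k)$, it also provides an $f'\in\ker d_*$ with $A(f-f')\in bP_{n+1}$. Lemma \ref{lem:stable}(a) gives $d_*(f)=d_*(f-f')=0$, which is (b).

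For the corollary, take the exact sequence of the pair $(\wt\Diff_\del(D^k),\Diff_\del(D^k))$. In it $\pi_j\wt\Diff_\del(D^k)=\Theta_{k+j+1}$, and the inclusion induces $A$. Apply (a) to $(i,n)$ and to $(i+1,n+1)$. The bound on $T$ comes from Lemma \ref{lem:stable}(a).
\end{proof}

We now prove the four lemmas.

\begin{proof}[Proof of Lemma \ref{lem:stable}]
(a) Let $G_k$ be the monoid of self-equivalences of $S^{k-1}$. The map $d_*$ factors through $\pi_n(G_k/O_k)$, which is isomorphic to $\pi_n(G/O)$ for $n<2k-3$ \cite{Hae}. So $d_*(f)$ depends only on the normal invariant of $A(f)$. This proves the first claim and shows that $\im(d_*)$ is finite. It is a $2$-group, since $d_*$ vanishes at odd primes for $i<k-3$ \cite{B-L}. The remaining claims therefore follow from the inclusions $2\Gamma^n_{j+1}\subset\Gamma^n_{j+2}$ for $0\leq j<i$.

To see these, put $m=n-j-2$ and consider the fibration of the smooth concordance space,
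\[\Diff_\del(D^{m+1})\to C(D^m)\to\Diff_\del(D^m).\]
Its boundary map commutes with $A$ up to sign. Let $\rho$ be conjugation by the reflection in the last coordinate of $D^m$. The stabilisation map $C(D^{m-1})\to C(D^m)$ spins a concordance through a half-disk, so its image is fixed by $\rho$. It is onto on $\pi_j$ by Igusa's stability theorem \cite{I}. Hence, for $f\in\pi_j\Diff_\del(D^{m+1})$, the class $f-\rho f$ dies in $\pi_jC(D^m)$ and lifts to $\pi_{j+1}\Diff_\del(D^m)$. Conjugation by a reflection reverses the orientation of a twisted sphere, so $A(f-\rho f)=2A(f)$.

(b) There is an exact sequence
\[\pi_n(O/O_k)\to\pi_nF\to\pi_n(PL/O,PL_k/O_k).\]
The first group is $\pi_n^s(\R P^\infty/\R P^{k-1})$. By the Atiyah--Hirzebruch spectral sequence it is finite, of order bounded in terms of $l$. As $\pi_n(PL/O)$ is also finite, every $\bar z$ has finite order.

It remains to bound the torsion of the third group, which by smoothing theory \cite{B-L} is $\pi_i(\wt\Diff_\del(D^k)/\Diff_\del(D^k))$. Hatcher's spectral sequence \cite[\S2]{Hat} converges to it in total degree $i-1$. In the stable range it has $E^2_{ab}=H_a(\Z/2;\pi_b\mathcal C)$, for some involution on the homotopy groups of the stable concordance space $\mathcal C$ of a point. These groups are finitely generated \cite{D,W-J-R}; let $e'>0$ annihilate their torsion for $b\leq i$. The groups $E^2_{ab}$ with $a>0$ are annihilated by $2$. If $y\in\pi_b\mathcal C$ has finite order in the coinvariants $E^2_{0b}$, then its norm is a torsion element of $\pi_b\mathcal C$ which represents $2y$. So $2e'$ annihilates the torsion of $E^2_{0b}$, and also that of $E^\infty_{0b}$, which is a quotient by a torsion subgroup. Thus $2^ie'$ annihilates the torsion of the abutment.
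\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sequence}]
The pair $(B',\hB)$ fibres over the $r$-connected space $B'$ with $k$-connected fibre $(\mathrm{cone}(F),F)$. By the Serre spectral sequence, the inclusion of the fibre is a homology isomorphism in degrees up to $k+r=n+4$. The Thom isomorphism and the theorems of Whitehead and Freudenthal give
\[\pi_nF\cong\pi_n^sF\cong\Omega_{n+1}(B',\hB).\]
So \eqref{eq:seq} is the exact bordism sequence of the pair.

Let $F'$ be the fibre of $B'\to BPL$. The fibre of $\hB\to BPL$ is $F'\times F$, and $\pi_jF'=0$ for $j\geq t$. Twist the bounding framing of $S^n$ by $z$. The resulting framed manifold represents $\pm J(z)$. Its $\hB$-structure differs from the bounding one by the image of $z$ in $\pi_n(F'\times F)=\pi_nF$, which is $\bar z$. Hence $u(J(z))=\pm\iota(\bar z)$.
\end{proof}

For Lemma \ref{lem:geometry} we show that $B'$-manifolds are essentially fibre bundles with $k$-dimensional fibre. Since $k\geq2q+1$, there is a compact $k$-dimensional PL handlebody $P\simeq K$, with handles of index at most $q$, whose stable tangent bundle is classified by $K\to BPL$ \cite{W1}. So $P$ is an $r$-connected $B'$-manifold with simply connected boundary, and $P\to B'$ is $t$-connected. A \emph{$P$-bundle} is a PL bundle with fibre $P$ together with a trivialisation of its fibrewise boundary.

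We use the following consequence of Morlet's disjunction lemma and the Alexander trick \cite[Chapter 3]{B-L-R}. For a compact $r$-connected PL manifold $P$ with simply connected boundary and of dimension large compared with $r$, the groups of block automorphisms and of automorphisms of $P$ relative to $\del P$ satisfy
\begin{equation}\label{eq:morlet}
\pi_j\bigl(\wt{PL}_\del(P),PL_\del(P)\bigr)=0\qquad\text{for } j\leq r-2.
\end{equation}
We need this only for $j\leq l$, and any larger $r$ depending only on $l$ would serve equally well.

For even $N\in\{n,n+1\}$, let $Q_0^N$ be the framed Milnor or Kervaire plumbing, and let $Q^N=Q^N_0\cup D^N$ be the corresponding closed PL manifold. As $\pi_{N-1}F'=0$, the framing of $Q_0^N$ extends to a $B'$-structure on $Q^N$. For odd $N$ put $Q^N=\emptyset$.

\begin{lemma}\label{lem:fibring}
Let $j\in\{l,l+1\}$ and $N=k+j$. Let $E_0\to S^{j-1}$ be a $P$-bundle, and let $W$ be a compact $B'$-manifold with
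\[\del W=E_0\cup(\del P\times D^j),\]
such that $W\to B'$ restricts to a $t$-connected map on a fibre of $E_0$. Then for some $c\in\Z$, the manifold $W\sqcup cQ^N$ is $B'$-bordant, relative to the boundary, to the total space of a $P$-bundle over $D^j$ which extends $E_0$. If $N\equiv2\pmod4$, we can take $c\in\{0,1\}$.
\end{lemma}

\begin{proof}
Put $\mu=\lfloor N/2\rfloor$, so that $q\leq\mu-5$ and $t\geq\mu+4$. The manifold $\del W$ is the union of two copies of $P\times D^{j-1}$ along their boundaries. It is obtained from one of them by attaching handles of index at least $N-1-q\geq\mu+4$. Hence $\del W\to B'$ is an isomorphism on homotopy groups in degrees up to $\mu+3$.

By surgery below the middle dimension \cite[Chapter 1]{W2}, we make $W\to B'$ $\mu$-connected. Then $(W,\del W)$ is $(\mu-1)$-connected. By duality, $W$ has no homology or cohomology, with any coefficients, above degree $\mu+1$. So $W\to B'$ lifts up to homotopy to a map $g\colon W\to K$. This map is $\mu$-connected, and its restriction to $\del W$ is $(\mu+3)$-connected. Replacing $K$ by the mapping cylinder of $g$, we have
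\[H_b(K,W)=0\ \text{ for } b\neq\mu+1,\mu+2,\qquad H_b(K,\del W)=0\ \text{ for } b\leq\mu+3.\]

We claim that $(K,\del W)$ is a Poincar\'e pair with fundamental class $g_*[W]$. The cap product with this class is the composite
\[H^{N-b}(K)\to H^{N-b}(W)\cong H_b(W,\del W)\to H_b(K,\del W).\]
For $b\geq\mu+3$ both arrows are isomorphisms. For $b\leq\mu+2$ the target is zero, and so is the source because $N-b>q$. As $K$ and $\del W$ are simply connected, the claim follows.

The stable tangent bundle of $W$ is pulled back along $g$. So $g$ is a normal map of degree one which is the identity on the boundary. Its surgery obstruction lies in $L_N(\Z)$. Up to a collar, $W\# Q^N$ is the boundary connected sum of $W$ with the framed manifold $Q_0^N$, and forming this sum changes the obstruction by a generator. After adding $c$ copies of $Q^N$, for a suitable $c$ as in the statement, we can therefore do surgery relative to the boundary to obtain a homotopy equivalence $W'\to K$ \cite{Br2,W2}. The trace of these surgeries is a $B'$-bordism. The inclusion of a fibre of $E_0$ in $W'\simeq K$ is a $(\mu+3)$-connected map between simply connected spaces of homotopy dimension at most $q$. It is thus a homotopy equivalence.

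Write $D^j=D^{j-1}\times[0,1]$, and trivialise $E_0$ over the bottom and the sides. Then $W'$ is a simply connected $h$-cobordism, relative to the sides, between the parts of $E_0$ over the bottom and the top. By the PL $h$-cobordism theorem, the trivialisation extends to a PL homeomorphism
\[h\colon W'\to P\times D^{j-1}\times[0,1]\]
which is the identity on $\del P\times D^j$. Now trivialise $E_0$ over the top as well. There $h$ becomes an automorphism of $P\times D^{j-1}$ which fixes $\del P\times D^{j-1}$ and preserves the fibres over $\del D^{j-1}$. By \eqref{eq:morlet} it is concordant, relative to the boundary, to one which preserves all fibres. Change $h$ by this concordance in a collar of the top. Then $h$ followed by the projection to $D^j$ makes $W'$ a $P$-bundle which extends $E_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geometry}]
If $E\to D^j$ is a $P$-bundle, then the tangent microbundle of $E$ is the sum of the vertical one, which has rank $k$, and a trivial bundle. So a $B'$-structure on $E$ determines a $\hB$-structure, compatibly with restriction to the boundary.

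For $j\in\{l,l+1\}$, consider the $P$-bundles $E\to D^j$ with $B'$-structure which agree with $P\times D^j$ along the whole boundary. Their concordance classes form a group under juxtaposition in one coordinate of $D^j$, just as for homotopy groups. The closed $\hB$-manifold
\[X_E:=E\cup_\del-(P\times D^j)\]
defines a homomorphism from this group to $\Omega_{k+j}(\hB)$. For a closed $B'$-manifold $X$ of dimension $N=k+j$, Lemma \ref{lem:fibring} applied to $(P\times D^j)\sqcup X$ gives $E$ and $c$ with
\begin{equation}\label{eq:generate}
[X]=[X_E]-c[Q^N]\in\Omega_N(B').
\end{equation}

(a) By Lemma \ref{lem:sequence}, $\bar z\in\ker(\iota)$ whenever $J(z)=0$. Conversely, $\ker(\iota)=\im(o)$. Take $j=l+1$ in \eqref{eq:generate}. Since $X_E$ is a $\hB$-manifold, $o(X_E)=0$. So $\im(o)$ is generated by $o(Q^{n+1})$, and is zero if $n$ is even. If $n$ is odd, the framed manifold $Q_0^{n+1}$ is a $\hB$-manifold, so $o(Q^{n+1})$ is represented by the remaining disk. Thus $o(Q^{n+1})=\pm\bar z$, where $z\in\pi_nPL$ compares the framing of $\del Q_0^{n+1}=S^n$ with that of the disk. This framed sphere bounds, so $J(z)=0$.

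(b) Take $j=l$, and let $\mathcal F\subset\Omega_n(\hB)$ be the group of classes $[X_E]$. Suppose that $X_E$ bounds a $B'$-manifold $W$. Let $E_0$ be the $P$-bundle over $\del(D^l\times[0,1])$ which is $E$ over the top and the product elsewhere. Up to a collar, $X_E$ is $E_0\cup(\del P\times D^{l+1})$. By Lemma \ref{lem:fibring} it bounds a $P$-bundle over $D^{l+1}$ with $B'$-structure, and so it bounds a $\hB$-manifold. Hence $p$ is injective on $\mathcal F$.

By \eqref{eq:generate}, the group $\Omega_n(B')/p(\mathcal F)$ is zero if $n$ is odd, and has order at most two if $n\equiv2\pmod4$. If $n\equiv0\pmod4$, it is generated by $Q^n$, which has signature $8$. Each $X_E$ has signature zero: it arises from $P\times D^l$ by attaching handles of index at least $n-q$, so it has no homology in degree $n/2$. The group is therefore infinite cyclic.
\end{proof}

For Lemma \ref{lem:divisible}, let $H=H\mathbb F_2$ and let $I$ be the fibre of $\Sph\to H$. A map $S^n\to\Sph$ has Adams filtration at least $s$ if and only if it lifts to $I^{\wedge s}$. Call a spectrum $Z$ \emph{$s$-nilpotent} if $I^{\wedge s}\wedge Z\to Z$ is null, and \emph{nilpotent} if this holds for some $s$. The following facts are immediate from the definition.
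\begin{itemize}
\item $H$-modules are $1$-nilpotent. This applies to $Z/2$ for every $H\Z$-module $Z$.
\item If $Z$ is $s$-nilpotent, so are its retracts and all spectra $Y\wedge Z$.
\item An extension of an $s$-nilpotent by an $s'$-nilpotent spectrum is $(s+s')$-nilpotent.
\item If $Z$ is $s$-nilpotent, any map $\Sph\to Z$ kills all elements of $\pi_*^s$ of Adams filtration at least $s$.
\end{itemize}

\begin{lemma}\label{lem:nilpotent}
The spectrum $MB/2$ is nilpotent.
\end{lemma}

\begin{proof}
We work $2$-locally. The finite spectra $V$ such that $MB\wedge V$ is nilpotent form a thick subcategory $\mathcal T$. We must show that it contains the spectra of type $1$.

\medskip\noindent\emph{Step 1: $\mathcal T\neq0$.} Let $R$ be the Thom spectrum of the $r$-connected cover of $BO$, with Thom class $U$. There is a map of ring spectra $R\to MB$, so $MB$ is a retract of $MB\wedge R$. It suffices to find a finite $V\neq0$ such that $R\wedge V$ is a wedge of suspensions of $H$. Results of this kind are known (see \cite{Ho}); we include a proof.

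The Milnor primitive $P^0_b\in\mathcal A$ is a derivation of degree $2^b-1$. By the splitting principle, $P^0_bU$ is $U$ times the power sum of degree $2^b-1$ in the Stiefel--Whitney roots. The virtual bundle $\bigotimes_{j=0}^r(L_j-1)$ over $(\R P^\infty)^{r+1}$ comes from the smash product, so it lifts to the $r$-connected cover of $BO$. By inclusion and exclusion, its power sum consists of those monomials of
\[(x_0+\dots+x_r)^{2^b-1}=\prod_{a<b}\bigl(x_0^{2^a}+\dots+x_r^{2^a}\bigr)\]
which involve every variable. There is no cancellation in this product, so $P^0_bU\neq0$ for $b>r$.

Let $\mathcal E_b\subset\mathcal A$ be the Hopf subalgebra dual to $\mathbb F_2[\xi_b]/(\xi_b^{2^b})$. It is exterior on the Milnor basis elements $P^a_b$ with $a<b$, and its only non-zero primitive is $P^0_b$. For $b>r$, the coalgebra map $\mathcal E_b\to H^*R$ given by acting on $U$ is therefore injective. By the Milnor--Moore theorem \cite[Theorem 4.4]{Mi-Mo}, $H^*R$ is free over $\mathcal E_b$.

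The finitely many $P^a_b$ with $a<b\leq r$ lie in one of the finite Hopf subalgebras $\mathcal A(m)$. By Mitchell \cite{Mit} there is a finite $V\neq0$ whose cohomology is free over $\mathcal A(m)$. Then $H^*R\otimes H^*V$ is free over $\mathcal A(m)$ and over every $\mathcal E_b$ with $b>r$. So its $P^a_b$-homology vanishes for all $a<b$. By Adams and Margolis \cite{A-M}, a bounded below module with this property is free over $\mathcal A$. As $R\wedge V$ has finite type, it is a wedge of suspensions of $H$.

\medskip\noindent\emph{Step 2: lowering the type.} By the thick subcategory theorem \cite{H-S}, $\mathcal T$ consists of the finite spectra of type at least $h$, for some $h$. Suppose that $h\geq2$, and let $V$ have type $h-1$. By the periodicity theorem \cite{H-S} there is a map $v\colon\Sigma^dV\to V$, with $d>0$, such that the cofibres of its iterates have type $h$. We will show that $MB\wedge v^c$ is null for some $c$. Then $MB\wedge V$ is a retract of $MB\wedge\mathrm{cofibre}(v^c)$. Thus $V\in\mathcal T$, a contradiction.

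Let $DV$ be the dual of $V$, and let $w_c\colon\Sigma^{dc}V\wedge DV\to\Sph$ be adjoint to $v^c$. Choose $b$ so large that $v^b\wedge DV$ is zero on ordinary cohomology with all coefficients; this is possible for reasons of degree. For large $a$, the map $\Sigma^{da}(v^b\wedge DV)$ is the stabilisation of a map $g\colon Y'\to Y$ of $r$-connected finite complexes whose reduced homology groups are $2$-groups. Put $c=a+b$. Then $w_a$ corresponds to a map $Y\to\Omega^\infty_0\Sph\simeq SG$, and $w_c$ corresponds to its composite with $g$.

By Sullivan's theorem, the $4$-connected cover of $G/PL$ is $2$-locally a product of Eilenberg--MacLane spaces \cite[Chapter 4]{Ma-Mi}. So the composite $Y'\to Y\to SG\to G/PL$ is null, and $Y'\to SG$ lifts to $SPL$. This lift is the clutching function of a stable PL bundle over $\Sigma Y'$, whose Thom spectrum is the cofibre of $\pm w_c$. As $\Sigma Y'$ is $r$-connected, the unit $\Sph\to MB$ extends over this cofibre. Hence the unit kills $w_c$, or equivalently
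\[\Sigma^{dc}V\xrightarrow{v^c}V\to MB\wedge V\]
is null. Smashing with $MB$ and using its multiplication shows that $MB\wedge v^c$ is null.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:divisible}]
By Lemma \ref{lem:nilpotent}, $MB/2$ is $s'$-nilpotent for some $s'$ which depends only on $l$. The fibre of $\hB\to B$ is $\Phi=\Phi'\times F$. It is $(q-1)$-connected, and $\pi_j\Phi=0$ for $t\leq j<k$. By Freudenthal's theorem, $\pi_j^s\Phi=\pi_j\Phi$ for $j\leq2q-2$. So for $j\leq n+1$, the group $\pi_j^s\Phi$ vanishes unless
\[q\leq j<t\qquad\text{or}\qquad 2q-1\leq j\leq n+1.\]
There are at most $2l+25$ such degrees, whatever the value of $k$.

The cofibre $Z$ of $M\hB\to MB$ is the homotopy colimit of a parametrised spectrum over $B$ with fibre $\Sigma^{\infty+1}\Phi$. Let $Z'$ be the homotopy colimit of its fibrewise Postnikov truncation to degrees $\leq n+2$. Let $M'$ be the fibre of $MB\to Z\to Z'$. Homotopy colimits preserve connectivity, so $M\hB\to M'$ is an isomorphism on $\pi_n$.

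The fibrewise Postnikov tower gives a filtration of $Z'$ with at most $2l+25$ non-zero quotients. A parametrised Eilenberg--MacLane spectrum over a simply connected space is constant. So each quotient has the form $B_+\wedge\Sigma^jH\pi$, and is an $H\Z$-module. It follows that $M'/2$ is $(s'+2l+25)$-nilpotent, and that $M'/2^a$ is $s$-nilpotent for
\[s=a(s'+2l+25).\]
If $x$ has Adams filtration at least $s$, then it maps to zero in $\pi_n(M'/2^a)$. Hence $u(x)$ is divisible by $2^a$ in $\pi_nM'=\Omega_n(\hB)$.
\end{proof}

\section{Concluding remarks}\label{s:cr}
We close with the origins of the method, its limits, and a conjecture.

\medskip\noindent\textbf{1.}
Killing cohomology near the middle dimension, so that an invariant of framed manifolds becomes visible in a Thom spectrum, is the idea of Browder's work on the Kervaire invariant \cite{Br1}. The space $B'$ does this for a range of degrees. Lemma \ref{lem:fibring} combines surgery over a fibration, in the manner of Kreck \cite{K}, with a version of Winkelnkemper's open books \cite{Win} in which the pages are parametrised by a sphere. Adams filtration and the unit maps of highly connected Thom spectra were used to study homotopy spheres by Stolz \cite{S} and by Burklund, Hahn and Senger \cite{B-H-S}.

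\medskip\noindent\textbf{2.}
Our theorems concern diffeomorphisms, but the proof needs PL manifolds twice. The smooth version of \eqref{eq:morlet} fails already for disks. The smooth version of Lemma \ref{lem:nilpotent} fails because the $\alpha$-invariant detects elements of arbitrarily high Adams filtration. Because we use the theorems of Hopkins and Smith, we obtain no explicit values for $s_i$ or $c_i$.

\medskip\noindent\textbf{3.}
Theorem \ref{thm:main} cannot hold for all large $n$. Let $i\geq2$, let $n=2^j$ be large, and suppose that both (a) and (b) hold. Then
\[\pi_n^s=J(\pi_nPL_{n-3})+J(\pi_nO).\]
Since $\pi_nO_{n-3}\to\pi_nO$ is onto \cite{Ba-Ma}, every element of $\pi_n^s$ would desuspend to $S^{n-3}$. But Mahowald's element $\eta_j$ has sphere of origin $S^{n-2}$, with Hopf invariant $\nu$ \cite{M,M-R}. The same example shows that the hypothesis on Adams filtration in Theorem \ref{thm:adams} cannot be dropped. We do not decide which of (a) and (b) fails here. A'Campo's unpublished claim that $d_*=0$ for $i=2$, discussed in \cite{B-L,C-S-S2}, would imply that $\Gamma_3^{n}\neq\Theta_{n}$ for these $n$. Theorem \ref{thm:main} proves his claim for almost all $k$.

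\medskip\noindent\textbf{4.}
We expect that, modulo $bP_{n+1}$, a failure to desuspend is the only source of exceptions.

\begin{conjecture}
For every $i$ there is an $m_i$ such that, for all large $n$, the conclusion of Theorem \ref{thm:adams} holds for every $\Sigma\in\Theta_n$ whose normal invariant has a representative which desuspends to $S^{n-m_i}$.
\end{conjecture}

\end{document}
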